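\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\hs}{\hbar_{\mathrm s}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Exact Free Normal Form and Absolutely Continuous Quasienergy Spectrum of the Kicked Particle for Arbitrary Chaos Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasienergy spectrum of the quantum kicked particle is known to contain regular subspectra that do not depend on the chaos strength. We prove that this regularity extends to the whole evolution. For every analytic periodic potential, every kick strength and every value of Planck's constant, the one-period operator is conjugate to a free propagator with a periodically modified dispersion law. The conjugation respects lattice translations and Galilean boosts. The regular subspectra are therefore \emph{complete}, and for a scaled Planck constant $l/q$ they form exactly $q$ ladders at almost every quasimomentum. The spectrum on the line is \emph{purely absolutely continuous}, and the kicked particle is unitarily equivalent to the free one. Every normalizable wavepacket spreads ballistically in position.
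\end{abstract}
\maketitle

The kicked rotor \cite{ccif} has long been the standard example of a chaotic system whose quantum dynamics is far more regular than its classical one. Fishman, Grempel and Prange \cite{fgp} traced the suppression of its chaotic diffusion to a localization of the quasienergy (QE) states in momentum. Bourgain \cite{bou} proved this localization for weak kicks and typical parameters. Arbitrary couplings have been reached, for almost every frequency, in related nearest-neighbor models: electric quantum walks \cite{cw} and, very recently, lattice Schr\"odinger operators with quadratic phases \cite{sw,jsy}. Localization of the rotor fails at quantum resonance \cite{gu} and for some irrational values of $\hs=\hbar/(2\pi)$ \cite{cg}.

Cold-atom experiments \cite{exp} realize a kicked \emph{particle} on a line, which decomposes into rotors labeled by a conserved quasimomentum $\beta$ \cite{wgf,dd}. Dana \cite{dana} showed that the boosts $\hat T_j=\exp(2\pi ij\hat x/\hbar)$, $j$ integer, turn a QE level $\omega$ at quasimomentum $\beta$ into a regular subspectrum
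\begin{equation}
\omega_j=\omega+2\pi j\beta+\pi j^2/\hs \pmod{2\pi}. \label{sub}
\end{equation}
He also showed that wavepackets built from one subspectrum evolve with free frequencies. That construction takes the QE states as given, and its wavepackets are not normalizable on the line. It leaves open whether these states are complete, what the spectral type of the particle is, and how a normalizable wavepacket moves. To our knowledge, answers for strong kicks were available only at the main resonances, $\hs$ integer, where the problem is exactly solvable \cite{wgf,dd,lin}.

Here we answer these questions for all parameter values. Consider the one-period operator
\begin{equation}
\hat U=\exp[-i\hat p^2/(2\hbar)]\exp[-ikV(\hat x)/\hbar]
\end{equation}
on $L^2(\mathbb R)$, where $V$ is real, $2\pi$-periodic and analytic. For \emph{every} $\hbar>0$ and \emph{every} real $k$ we prove the following.

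\emph{(i) There are a real, measurable, $2\pi$-periodic function $f$ and a unitary $\hat{\mathcal S}$, commuting with the translation by $2\pi$ and with all $\hat T_j$, such that}
\begin{equation}
\hat U=\hat{\mathcal S}\,e^{-i\omega(\hat p)}\,\hat{\mathcal S}^{-1},\qquad \omega(p)=\frac{p^2}{2\hbar}+f(p). \label{nf}
\end{equation}
\emph{For almost every (a.e.) $p$, the QE state $\hat{\mathcal S}|p\rangle$ is exponentially localized in momentum.}

\emph{(ii) The spectrum of $\hat U$ is purely absolutely continuous, with infinite multiplicity at a.e. QE. Hence $\hat U$ is unitarily equivalent to $\exp[-i\hat p^2/(2\hbar)]$.}

\emph{(iii) As $s\to\infty$, $\hat U^{-s}\hat x\hat U^s/s$ converges in the strong resolvent sense to a velocity $\hat v=\hat{\mathcal S}v(\hat p)\hat{\mathcal S}^{-1}$. The function $v(p)-p$ is $2\pi$-periodic, and $\hat v$ has no eigenvalues.}

Result (ii) does not follow from (i), since $f$ is only measurable. For static periodic potentials, absolute continuity \cite{th} and ballistic motion \cite{ak} rest on the analyticity of isolated Bloch bands. Here the levels at fixed $\beta$ are dense, and that tool is missing. We replace it by boundary uniqueness for analytic functions of $\beta$. The proof has four steps: (A) a determinant bound that forbids flat bands; (B) absence of acceleration; (C) localization at a.e. $\beta$; (D) nonvanishing of the group velocity. Earlier ideas used in these steps are credited in note \cite{ideas}.

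We begin by fixing notation. Write $L^2(\mathbb R)=L^2((0,1);\ell^2(\mathbb Z))$, with basis vectors $e_n$ representing $e^{i(n+\beta)x}$, and let $Ne_n=ne_n$. Then $\hat U$ acts at quasimomentum $\beta$ as
\begin{equation}
U_\beta=D_\beta W,\qquad D_\beta e_n=d_ne_n,\qquad d_n=e^{-i\hbar(n+\beta)^2/2},\qquad W=e^{-i\Phi},
\end{equation}
where $\Phi=kV/\hbar$. The matrix elements of $\Phi$ and $W$ decay exponentially away from the diagonal. For all real $\beta$,
\begin{equation}
(U_{\beta+1})_{mn}=(U_\beta)_{m+1,n+1},\qquad U_{\beta+1/\hs}=e^{-i(2\pi\beta+\pi/\hs)}U_\beta. \label{sym}
\end{equation}
We call these the shift and boost symmetries; the second gives (\ref{sub}). By the first, it suffices to work on one unit interval of $\beta$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, $\langle n\rangle=1+|n|$, and $c,C$ for positive constants.

Let $P$ project on $n\ge0$ and put $\bar P=1-P$. The current through the origin,
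\[
J=U_\beta^{-1}PU_\beta-P=W^*PW-P,
\]
satisfies $|J_{mn}|\le Ce^{-c(|m|+|n|)}$ and is trace class. Define
\begin{equation}
M_0=P+\bar PW,\qquad M_1=\bar P+PW,\qquad\text{so that}\quad M_1^*M_1-M_0^*M_0=2J. \label{flux}
\end{equation}
Splitting $\Phi$ into its negative and nonnegative harmonics writes $W$ as a product of two commuting triangular operators with triangular inverses. Thus $PWP$ and $\bar PW\bar P$ are invertible on the ranges of $P$ and $\bar P$, and $M_0$, $M_1$ are invertible. Finally, set
\begin{equation}
Q(\beta,\lambda)=\lambda^{-1}D_\beta P+\lambda D_\beta^{-1}\bar P .
\end{equation}
Since $|d_n|=\exp[\hbar(n+\Re\beta)\Im\beta]$, for $|\lambda|=1$ this is a contraction in the half-strip $0\le\Re\beta\le1$, $\Im\beta\le0$.

Our first step concerns the evolution with weak loss at $n\geq0$ and weak gain at $n<0$. Let $R_r=rP+r^{-1}\bar P$, $0<r<1$.

\emph{(A) There are a bounded injective operator $\mathcal K$, a finite measure $\mu$ equivalent to Lebesgue measure on $(0,1)$, and functions $\Delta_r(\beta,\lambda)$ such that, for $|\lambda|=1$ and all $\psi\in\ell^2$,}
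\begin{equation}
|\Delta_r|\,\|\mathcal K\psi\|\le\frac{\|(\lambda-R_rU_\beta)\psi\|}{\sqrt{1-r^2}},\qquad \int_0^1\big|\log|\Delta_r|\big|\,d\mu(\beta)\le C. \label{A}
\end{equation}
\emph{Here $\mathcal K$, $\mu$ and $C$ do not depend on $r$ or $\lambda$.}

To prove this, write $M_1M_0^{-1}=S_0|S|$ in polar form, with $S_0$ unitary. By (\ref{flux}), $|S|=(1+H)(1-H)^{-1}$ with $H$ self-adjoint, trace class and of norm less than $1$. Choose a positive injective Hilbert--Schmidt operator $K$ that commutes with $H$ and satisfies $K^2\ge2|H|$. Then $H=KH_0K$ with $H_0=H_0^*$ and $\|H_0\|\le1/2$. For $\beta$ in the half-strip put
\[
\Gamma=rQS_0,\qquad Z=K(1-\Gamma)^{-1}(1+\Gamma)K,\qquad \Xi=(1+Z)^{-1}(1-ZH_0),\qquad \Delta_r=\det\Xi .
\]
The operator $Z$ is trace class, and
\begin{equation}
\Re Z=K(1-\Gamma)^{-1}(1-\Gamma\Gamma^*)(1-\Gamma^*)^{-1}K\ \ge\ (1-r^2)K(1-\Gamma)^{-1}(1-\Gamma^*)^{-1}K. \label{reZ}
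\end{equation}
So $\Theta=(1+Z)^{-1}(1-Z)$ is a contraction. With $B=(1+H_0)/2$, which lies between $1/4$ and $3/4$, we have $\Xi=1-(1-\Theta)B$. Hence
\[
B^{1/2}\Xi B^{-1/2}=(1-B)+B^{1/2}\Theta B^{1/2}.
\]
This is a compression of $1\oplus\Theta$, so it is a contraction. The determinant of a contraction is at most its least singular value in modulus. Therefore
\begin{equation}
|\Delta_r|\le1,\qquad |\Delta_r|\,\|\xi\|\le\sqrt3\,\|\Xi\xi\|\quad\text{for all }\xi. \label{det}
\end{equation}

Now let $\beta$ be real and $y=(M_0-rQM_1)\psi$. Comparing the rows $n\ge0$ and $n<0$ separately gives $\|y\|\le\|(\lambda-R_rU_\beta)\psi\|$. Also
\[
M_0-rQM_1=[(1-\Gamma)-(1+\Gamma)H](1-H)^{-1}M_0 .
\]
With $\mathcal K=K(1-H)^{-1}M_0$ this yields
\[
\Xi\,\mathcal K\psi=(1+Z)^{-1}K(1-\Gamma)^{-1}y .
\]
By (\ref{reZ}) and $4\Re Z\le(1+Z)(1+Z)^*$, the operator acting on $y$ has norm at most $(1-r^2)^{-1/2}/2$. Together with (\ref{det}), this proves the first inequality in (\ref{A}).

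The function $\Delta_r$ is analytic inside the half-strip. It is continuous up to the boundary, because $Q$ is strongly continuous and $K$ is Hilbert--Schmidt. At $\beta=1/2-ib$ one has $\|Q\|=e^{-\hbar b/2}$. As $b\to\infty$, $\Delta_r$ therefore tends to $\det(1-H)/\det(1+K^2)>0$, uniformly in $r$ and $\lambda$. Fix a large $b$, and let $\mu$ be the harmonic measure of the half-strip at that point, restricted to $(0,1)$. Since $\log|\Delta_r|$ is subharmonic and nonpositive, the second inequality follows. This proves (A).

An immediate consequence is that \emph{there are no flat bands}. If $U_\beta\psi=\lambda\psi$ with $\psi\ne0$, the right side of the first inequality in (\ref{A}) is $O(\sqrt{1-r})$, so $\Delta_r(\beta,\lambda)\to0$ as $r\to1$. By Fatou's lemma, for fixed $\lambda$ this happens only on a null set of $\beta$. Note that the argument used only the unitarity of $W$, the invertibility of $M_0$ and $M_1$, and $\|J\|_1<\infty$.

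We next use the same bound to exclude uniformly accelerated states. Call a bounded measurable family $X(\beta)$ covariant if it obeys the first relation in (\ref{sym}) and has period $1/\hs$. Let $\tau(X)$ be the mean of $X_{00}(\beta)$ over a period. Shifting $\beta$ by integers shows that $\tau$ is a faithful trace. Conjugation by $U_\beta$ preserves covariance by (\ref{sym}). It also preserves $\tau$, since $W$ is covariant and $D_\beta$ is diagonal. The mean force during $s$ kicks is the covariant family
\begin{equation}
A_s=(U_\beta^{-s}NU_\beta^s-N)/s,\qquad A_1=-\Phi'(x).
\end{equation}

\emph{(B) $\tau(A_s^2)\to0$ as $s\to\infty$.}

Indeed, $A_s$ is a time average of $A_1$. By the mean ergodic theorem for the norm $\tau(X^*X)^{1/2}$, it converges as $s\to\pm\infty$ to one bounded self-adjoint covariant family $A$ that commutes with $U_\beta$. We must show that $A=0$. Let $\Pi$ be the spectral projection on $A>0$.

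By covariance, $A_s\to A$ strongly on $L^2((0,1);\ell^2)$. Hence $U^{-s}NU^s/s=A_s+N/s\to A$ in the strong resolvent sense. For $\phi$ in the range of $\Pi$ it follows that
\begin{equation}
\|\bar PU^s\phi\|\to0\quad(s\to+\infty),\qquad \|PU^s\phi\|\to0\quad(s\to-\infty). \label{cross}
\end{equation}
Put $\psi_r(\beta,\lambda)=\sum_{s\in\mathbb Z}r^{|s|}\lambda^{-s}U_\beta^s\phi(\beta)$. Then
\[
(\lambda-R_rU_\beta)\psi_r=(r^{-1}-r)\Big[\sum_{s<0}r^{|s|}\lambda^{-s}PU_\beta^{s+1}\phi-\sum_{s\ge0}r^s\lambda^{-s}\bar PU_\beta^{s+1}\phi\Big].
\]
By Parseval's identity and (\ref{cross}), the mean square of this vector over $(\beta,\lambda)$ is $o(1-r)$. So (A) gives $\mathcal K\psi_r\to0$ in measure.

On the other hand, $\langle h,\psi_r\rangle$ is the Poisson integral of the spectral measure $\langle h,E_\beta(\cdot)\phi(\beta)\rangle$ of $U_\beta$. It converges a.e. to the density of the absolutely continuous part of that measure. This density thus vanishes for $h$ in the range of $\mathcal K^*$, which is dense. Taking $\phi=\Pi e_n$ for all $n$, we conclude that $U_\beta$ has singular spectrum on the range of $\Pi(\beta)$, for a.e. $\beta$.

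Such a subspace carries no current: $\tr(\Pi J)=0$. By inner regularity it is enough to check this when the spectrum on the range of $\Pi$ lies in a compact null set. Fix $\delta>0$ and a finite-rank $J'$ with $\|J-J'\|_1\le\delta$. Split the null set into $o(s)$ parts $I_i$ of diameter at most $\delta/s$. Let $\mathcal F$ project on the span of the ranges of the operators $E_\beta(I_i)\Pi J'$; its rank is $o(s)$. For $0\le t<s$, the function $z^{-t}$ varies by at most $\delta$ on each $I_i$. Hence
\[
\|(1-\mathcal F)\Pi U_\beta^{-t}JU_\beta^t\|_1\le\delta+\delta\|J'\|_1 .
\]
Moreover, $\sum_{t<s}U_\beta^{-t}JU_\beta^t=U_\beta^{-s}PU_\beta^s-P$ has norm at most $1$. Multiplying this sum by $\Pi$ and taking the trace gives
\[
s\,|\tr(\Pi J)|\le\operatorname{rank}\mathcal F+s\delta(1+\|J'\|_1).
\]
Letting $s\to\infty$ and then $\delta\to0$ proves the claim.

Finally, $(A_1)_{ab}=\sum_mJ_{a-m,b-m}$. By covariance, $\tau(\Pi A_1)$ is therefore the mean of $\tr(\Pi J)$, which is zero. Since $\Pi$ is invariant, $\tau(\Pi A)=\tau(\Pi A_1)=0$, so $A\le0$. But $\tau(A)=\tau(A_1)=0$, because $\Phi'$ has zero mean. Thus $A=0$, and (B) is proved.

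We now show that the absence of acceleration forces localization.

\emph{(C) For a.e. $\beta$ there are $c,C>0$ such that every bounded $X$ commuting with $U_\beta$ satisfies}
\begin{equation}
|X_{mn}|\le C\|X\|e^{-c|m-n|}\qquad\text{whenever}\quad |m-n|\ge\tfrac12\max(|m|,|n|). \label{C}
\end{equation}

We use the blocks $\Lambda=[a\ell,(a+3)\ell)\cap\mathbb Z$, with $\ell=1,2,4,\dots$ and integer $|a|\le18$. Their length is $L=3\ell$. Let $\Phi_\Lambda$ be the compression of $\Phi$ to $\Lambda$, and put $W_\Lambda=\exp(-i\Phi_\Lambda)$ and $U_\Lambda=D_\beta W_\Lambda$. Define $A_{s,\Lambda}$ from the unitary matrix $U_\Lambda$ as $A_s$ was defined from $U_\beta$. The matrix elements of $W_\Lambda$ decay exponentially, uniformly in $\Lambda$. Duhamel's formula gives
\begin{equation}
\|(U_\beta-U_\Lambda)e_n\|\le Ce^{-c\,\dist(n,\Lambda^c)},\qquad n\in\Lambda. \label{duh}
\end{equation}
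Three properties hold for a.e. $\beta$ as $L\to\infty$ through these blocks.

The first is that the levels are evenly distributed. Let $Y$ be either $1$ or $A_{s,\Lambda}^2$, let $t\ne0$, and write $(U_\Lambda^tY)_{nn}=d_n^t\,a_n(\beta)$. Then $a_n$ is the same matrix element with $U_\Lambda$ replaced by $U_\Lambda/d_n$. Differentiating $a_n$ in $\beta$ inserts a factor $-i\hbar(N-n)$ at one of $O(|t|)$ places. We commute this factor to the right until it annihilates $e_n$. Every commutator is bounded, so $|a_n|+|a_n'|\le Ct^2$, with $C$ depending on $s$. The product $d_n^t\bar d_{n'}^{\,t}$ is a constant times $e^{-i\hbar t(n-n')\beta}$. One integration by parts then gives
\[
\int_0^1|\tr(U_\Lambda^tY)|^2d\beta\le C|t|\,L\log L .
\]
By Chebyshev's inequality and the Borel--Cantelli lemma, for a.e. $\beta$ and large $L$,
\begin{equation}
|\tr U_\Lambda^t|\le L^{3/4}\quad(1\le|t|\le L^{1/8}),\qquad \tr(U_\Lambda^tA_{s,\Lambda}^2)=o(L)\quad(s,\ t\ne0\text{ fixed}). \label{tr}
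\end{equation}

The second property is that the mean force is small. The function $g_s(\beta)=\|A_s(\beta)e_0\|^2$ is continuous and periodic, and (\ref{duh}) gives
\[
\tr A_{s,\Lambda}^2=\sum_{n\in\Lambda}g_s(\beta+n)+o(L)=L\bar g_s(\beta)+o(L).
\]
The limit $\bar g_s$ of the averages exists uniformly in the position of $\Lambda$, for rational and irrational $\hs$ alike; this is seen by approximating $g_s$ with trigonometric polynomials. The mean of $\bar g_s$ is $\tau(A_s^2)$. By (B) and Fatou's lemma, for a.e. $\beta$ we can fix $s$ such that
\begin{equation}
\bar g_s(\beta)<\theta^2,\qquad\theta=1/36. \label{small}
\end{equation}

The third property is that disjoint blocks of the same length do not resonate:
\begin{equation}
\dist\big(\operatorname{spec}U_\Lambda,\operatorname{spec}U_{\Lambda'}\big)\ge L^{-4}. \label{sep}
\end{equation}
Indeed, the QEs of $U_\Lambda$ can be chosen analytic in $\beta$, and their slopes are expectation values of $\hbar(N+\beta)$ in $\Lambda$. The difference of two QEs from disjoint blocks is thus monotone, with slope between $\hbar$ and $CL$ in modulus. It lies within $O(L^{-4})$ of $2\pi\mathbb Z$ on a set of measure $O(L^{-3})$. There are $L^2$ pairs of levels, so the Borel--Cantelli lemma applies again.

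Fix a $\beta$ with these three properties. We bound the cofactors of $z-U_\Lambda$ by an imaginary gauge transformation. The operator
\[
\Upsilon=\frac1s\sum_{t=0}^{s-1}U_\Lambda^{-t}NU_\Lambda^t-N
\]
has norm at most $Cs$ and satisfies $[N+\Upsilon,U_\Lambda]=U_\Lambda A_{s,\Lambda}$. For small $\epsilon>0$ and either sign, uniformly in $\Lambda$,
\[
\tilde U=e^{\pm\epsilon\Upsilon}e^{\pm\epsilon N}U_\Lambda e^{\mp\epsilon N}e^{\mp\epsilon\Upsilon}=U_\Lambda\pm\epsilon U_\Lambda A_{s,\Lambda}+O(\epsilon^2).
\]
Take $|z|=e^\kappa$ with $\kappa=\theta\epsilon$, and let $G=(z-U_\Lambda)^{-1}$. We have the expansion
\[
G^*G=(e^{2\kappa}-1)^{-1}\sum_{t\in\mathbb Z}e^{-\kappa|t|}(|z|U_\Lambda/z)^t .
\]
With (\ref{tr}), (\ref{small}) and the power series of the logarithm, we obtain for large $L$, uniformly in $\arg z$,
\[
\|G\|_2^2\le\frac L\kappa,\qquad \|GA_{s,\Lambda}\|_2^2\le\frac{\theta^2L}{2\kappa},\qquad \log|\det(z-U_\Lambda)|=\kappa L+o(L).
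\]

Write $z-\tilde U=(z-U_\Lambda)(1-T)$, where $T=G(\tilde U-U_\Lambda)$. The term of first order in $\tr T$ vanishes, because $\tr(G[N+\Upsilon,U_\Lambda])=0$. Consequently,
\[
|\tr T|\le C\epsilon^2\sqrt L\,\|G\|_2\le C\epsilon^{3/2}L,\qquad \tfrac12\|T\|_2^2\le\tfrac12\kappa L+C\epsilon^3L,
\]
with $C$ independent of $\epsilon$. Applying $\sigma\le e^{(\sigma^2-1)/2}$ to the $L-1$ largest singular values of $1-T$ gives Carleman's bound for the adjugate matrix,
\[
\|\adj(1-T)\|\le\exp\big(|\tr T|+\tfrac12\|T\|_2^2+\tfrac12\big).
\]
Fix $\epsilon$ so small that the right side is at most $e^{\kappa L+1/2}$. Then $\|\adj(z-\tilde U)\|\le e^{2\kappa L+o(L)}$. Undoing the gauge transformation, with both signs, we find
\begin{equation}
|\adj(z-U_\Lambda)_{mn}|\le e^{-\epsilon|m-n|+2\kappa L+o(L)}. \label{cof}
\end{equation}
The cofactors are polynomials in $z$, so by the maximum principle (\ref{cof}) also holds for $|z|=1$.

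Let $I$ be the set of points of the unit circle at distance at least $L^{-4}/2$ from $\operatorname{spec}U_\Lambda$. By (\ref{tr}) and the Erd\H os--Tur\'an inequality \cite{kn}, the number of eigenvalues in any arc differs from its uniform value by $O(L^{7/8})$. The function $w\mapsto\log\max(|z-w|,L^{-4}/2)$ has nonnegative mean and variation $O(\log L)$. Koksma's inequality \cite{kn} therefore gives $\log|\det(z-U_\Lambda)|\ge-CL^{7/8}\log L$ for $z\in I$. Combining this with (\ref{cof}), for large $L$,
\begin{equation}
|(z-U_\Lambda)^{-1}_{mn}|\le e^{-\epsilon L/12},\qquad z\in I,\quad |m-n|\ge L/6. \label{green}
\end{equation}

Let $m$ lie in the middle third of $\Lambda$, and let $z\in I$. The vector $\chi=(z-U_\Lambda)^{-1}e_m$ has norm at most $2L^4$. By (\ref{duh}) and (\ref{green}), $\|(z-U_\beta)\chi-e_m\|\le Ce^{-cL}$. Thus $\|E_\beta(I')e_m\|\le CL^4e^{-cL}$ for every subset $I'\subset I$ of diameter at most $e^{-cL}$. Summing the squares over $O(e^{cL})$ such subsets gives
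\[
\|E_\beta(I)e_m\|^2\le CL^8e^{-cL}.
\]

Now take $m,n$ far apart as in (\ref{C}), and choose $\ell$ with $4\ell\le|m-n|<8\ell$. Then $m$ and $n$ lie in the middle thirds of disjoint blocks $\Lambda$ and $\Lambda'$. By (\ref{sep}), the complement $I^c$ is at distance at least $L^{-4}/2$ from $\operatorname{spec}U_{\Lambda'}$. So the last bound also holds for $E_\beta(I^c)e_n$. Since $X$ commutes with $E_\beta$,
\[
|X_{mn}|\le\|X\|\big(\|E_\beta(I)e_m\|+\|E_\beta(I^c)e_n\|\big).
\]
This proves (C).

Three choices of $X$ give what we need from (C). With $X=U_\beta^s$, the orbit of each $e_m$ is precompact, so $U_\beta$ has pure point spectrum. Next take $X=|\varphi\rangle\langle\varphi'|$, with $\varphi$ and $\varphi'$ in one eigenspace and $\varphi$ fixed. All unit vectors of that eigenspace then obey a common exponential bound, so the eigenspace is finite dimensional.

Lastly, take $X$ diagonal in an orthonormal eigenbasis, with suitable phases. This gives $\sum_\varphi|\varphi_m\varphi_n|\le Ce^{-c(|m|+n)}$ for $m<0\le n$. Call a basis vector positive if $\|P\varphi\|^2\ge1/2$, and negative otherwise. For a positive vector, $\sum_{n\ge0}|\varphi_n|\ge2^{-1/2}$. Hence the sum of $|\varphi_m|$ over all positive vectors is at most $Ce^{-c|m|}$ for $m<0$. The same holds for the negative vectors and $m\ge0$. If $\Pi_+$ projects on the span of the positive vectors, then
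\begin{equation}
[\Pi_+,U_\beta]=0,\qquad \Pi_+=P+F,\qquad \|Fe_m\|\le Ce^{-c|m|}. \label{F}
\end{equation}
In particular, there are infinitely many vectors of each sign. An orthonormal sequence tends weakly to zero, so $\langle\varphi,N\varphi\rangle\to+\infty$ along the positive vectors and $\langle\varphi,N\varphi\rangle\to-\infty$ along the negative ones.

We turn to the dependence of the levels on $\beta$. Up to a null set of $\beta$, the eigenvalues are covered by countably many disjoint graphs $\lambda(\beta)$ over compact sets $\mathcal B\subset(0,1)$. On each $\mathcal B$, both $\lambda(\beta)$ and its eigenprojection $\Pi(\beta)$ are norm continuous \cite{meas}. We call these graphs pieces.

Let $\beta_0$ be a nonisolated point of $\mathcal B$. Write $U_0$, $\lambda_0$, $\Pi_0$ for the values at $\beta_0$, and $p_0=\hbar(N+\beta_0)$. For $\beta\in\mathcal B$,
\[
(\lambda(\beta)-\lambda_0)\,\Pi_0\Pi(\beta)=\Pi_0(U_\beta-U_0)\Pi(\beta).
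\]
Divided by $\beta-\beta_0$, the right side tends to $-i\lambda_0\Pi_0p_0\Pi_0$. Therefore $\lambda$ is differentiable along $\mathcal B$, and for a real number $v=v(\beta_0)$,
\begin{equation}
d\lambda/d\beta=-iv\lambda_0,\qquad \Pi_0p_0\Pi_0=v\Pi_0. \label{hf}
\end{equation}
This $v$ is the group velocity of the level.

\emph{(D) For each real $u$ and each piece, the set where $v=u$ has measure zero.}

It suffices to treat $u=0$. For general $u$, the shift symmetry lets us take $\beta=\beta'+u/\hbar$ with $0<\beta'<1$. Then $U_\beta$ is a phase times $D_{\beta'}e^{-iuN}W$, and the group velocities of the latter family are $v-u$. Statements (A) and (C) hold for it, and the argument below applies unchanged.

Suppose first that $v(\beta_0)=0$ at one point. We examine complex $\beta$ and $\lambda$ in the region
\begin{equation}
\eta=-\Im\beta>0,\qquad |\Re\beta-\beta_0|<2\eta,\qquad \eta/2\le|\lambda-\lambda_0|\le2\eta. \label{cone}
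\end{equation}
The operator $U_\beta$ is unbounded there, but
\[
M=M_0-QM_1=\mathcal N(\lambda-U_\beta),\qquad \mathcal N=\lambda^{-1}P-D_\beta^{-1}\bar P,
\]
is bounded and analytic. It is Fredholm of index zero, since $Q$ is compact. We claim that $M$ is invertible for small $\eta$, and that for each $m$
\begin{equation}
(\lambda-\lambda_0)\,\mathcal G(\beta,\lambda)\to\langle e_m,\Pi_0e_m\rangle,\qquad \mathcal G=\langle e_m,M^{-1}\mathcal Ne_m\rangle, \label{pole}
\end{equation}
uniformly in the region (\ref{cone}) as $\eta\to0$.

Consider any sequence in (\ref{cone}) with $\eta\to0$, and bounded vectors $\psi$ with $\|M\psi\|=O(\eta)$. The diagonal entries of $Q$ satisfy $|Q_n(\beta,\lambda)-Q_n(\beta_0,\lambda_0)|\le C\eta\langle n\rangle$. Hence
\begin{equation}
\|\langle N\rangle^{-1}(\lambda_0-U_0)\psi\|=O(\eta). \label{near}
\end{equation}
By (\ref{F}) at $\beta_0$, $J=F-U_0^{-1}FU_0$, and $F\langle N\rangle$ is bounded. So (\ref{near}) implies
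\[
\langle\psi,J\psi\rangle=\langle\psi,F\psi\rangle-\langle U_0\psi,FU_0\psi\rangle=O(\eta).
\]
With $\xi=M_1\psi$, the flux identity (\ref{flux}) now reads $\sum_n(1-|Q_n|^2)|\xi_n|^2=O(\eta)$. Since $1-|Q_n|^2\ge c\min(\eta|n|,1)-C\eta$, we get
\[
\sum_n\min(|n|,1/\eta)\,|\xi_n|^2\le C .
\]
Thus a subsequence of the $\psi$ converges in norm to some $\psi_\infty$. By (\ref{near}), $\psi_\infty$ lies in the range of $\Pi_0$.

Let $\varphi$ be any vector in that range. It decays exponentially, so we may expand $D_\beta D_{\beta_0}^{-1}$ against it:
\begin{align}
\langle\varphi,\mathcal N^{-1}M\psi\rangle&=(\lambda-\lambda_0)\langle\varphi,\psi\rangle+i(\beta-\beta_0)\langle p_0\varphi,U_0\psi\rangle+O(\eta^2)\notag\\
&=(\lambda-\lambda_0)\langle\varphi,\psi_\infty\rangle+o(\eta). \label{test}
\end{align}
The last step uses $\Pi_0p_0\Pi_0=0$. The left side is $O(\|M\psi\|)$, because the entries of $\mathcal N^{-1}$ are $O(e^{\hbar\eta|n|})$.

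If $\|\psi\|=1$ and $\|M\psi\|=o(\eta)$, then (\ref{test}) with $\varphi=\psi_\infty$ contradicts $|\lambda-\lambda_0|\ge\eta/2$. Hence $M$ is invertible for small $\eta$, with $\|M^{-1}\|\le C/\eta$. We may then apply (\ref{test}) to the bounded vectors $\psi=(\lambda-\lambda_0)M^{-1}\mathcal Ne_m$. Every limit point must equal $\Pi_0e_m$, which proves (\ref{pole}).

Now suppose that $v=0$ on a set of positive measure. By Egorov's theorem, we can pass to a compact subset $\mathcal B_0$ of positive measure, and choose $m$ and $\eta_0>0$, so that the following hold:
\begin{itemize}
\item $\langle e_m,\Pi(\beta_0)e_m\rangle$ is bounded below by a positive constant on $\mathcal B_0$;
\item $M$ is invertible in (\ref{cone}) for $\eta<\eta_0$, and (\ref{pole}) is uniform in $\beta_0\in\mathcal B_0$;
\item $\lambda(\beta_0)$ has Lipschitz constant $1/16$ on $\mathcal B_0$, and $\mathcal B_0$ has diameter less than $\eta_0/2$.
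\end{itemize}
For $\beta$ in the cone (\ref{cone}) of some $\beta_0\in\mathcal B_0$, with $\eta<\eta_0$, define
\[
h(\beta)=\oint\lambda\,\mathcal G(\beta,\lambda)\,d\lambda\Big/\oint\mathcal G(\beta,\lambda)\,d\lambda ,
\]
where the contour is $|\lambda-\lambda(\beta_0)|=\eta$. By (\ref{pole}), the denominator is nonzero if $\eta_0$ was chosen small enough, and $h(\beta)=\lambda(\beta_0)+o(\eta)$ uniformly.

If $\beta$ lies in two cones, the centers of the two contours differ by at most $\eta/4$. Both contours then lie in one annulus (\ref{cone}) and give the same value. The contour can also be held fixed under small changes of $\beta$. So $h$ is a well-defined analytic function on the union of the cones.

Consider the sawtooth domain
\[
\Omega=\{\beta:\ \dist(\Re\beta,\mathcal B_0)<-\Im\beta<\eta_0/2\}.
\]
It is a Jordan domain with rectifiable boundary, and that boundary contains $\mathcal B_0$. Around each of its points, the disk of radius $\eta/4$ lies in one of the cones. By Cauchy's estimate, $h'$ is bounded in $\Omega$ and tends to zero on $\mathcal B_0$. The Riesz--Privalov theorem \cite{gm} then gives $h'\equiv0$. Hence $\lambda(\beta_0)$, the boundary value of $h$, is constant on $\mathcal B_0$. This is a flat band, which (A) forbids. Thus (D) is proved.

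We can now construct the normal form (i). By (\ref{sym}) and (\ref{hf}), a shift preserves $v$, while a boost keeps the eigenvectors and adds $2\pi$ to $v$. By the remarks after (\ref{F}), each window $2\pi j\le v<2\pi(j+1)$ contains finitely many eigenvectors at a.e. $\beta$. For $0<\beta<1$, choose measurably an ordered orthonormal eigenbasis of the window $j=0$. Transport it to all real $\beta$ by shifts, and then to all windows by boosts. Ordering the windows by $j$, we obtain an eigenbasis that is ordered like $\mathbb Z$ and is compatible with both symmetries.

For a basis vector $\varphi$, let $\Pi_{\ge\varphi}$ project on the span of $\varphi$ and its successors. It differs from $\Pi_+$ by a finite-rank operator, so $P-\Pi_{\ge\varphi}$ is trace class by (\ref{F}). A trace-class difference of orthogonal projections has an integer trace \cite{ass}. Give $\varphi$ the label $n=\tr(P-\Pi_{\ge\varphi})$. Consecutive vectors receive consecutive labels, so
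\[
\mathcal S_\beta e_n=\varphi_n(\beta)
\]
defines a measurable unitary family.

A boost leaves the labels unchanged, and a shift moves them as it moves those of the $e_n$. Thus $\mathcal S_\beta$ is covariant, and the corresponding operator $\hat{\mathcal S}$ commutes with the translation by $2\pi$ and with all $\hat T_j$. The QE and the velocity of $\varphi_n(\beta)$ depend only on $p=\hbar(n+\beta)$. The boost symmetry gives
\[
\omega(p+2\pi)=\omega(p)+p/\hs+\pi/\hs\pmod{2\pi},\qquad v(p+2\pi)=v(p)+2\pi .
\]
So $\omega(p)-p^2/(2\hbar)$, taken modulo $2\pi$, and $v(p)-p$ are $2\pi$-periodic. This proves (i).

The subspectra (\ref{sub}) are exactly the sequences $\omega(p+2\pi j)$. They are labeled once each by $0\le p<2\pi$, and their states are complete. For rational $\hs=l/q$, with $l$ and $q$ coprime, the step $n\to n+q$ changes $p$ by $2\pi l$. The levels $\omega^{(n)}$ at fixed $\beta$ then satisfy
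\begin{equation}
\omega^{(n+gq)}=\omega^{(n)}+2\pi gl(\beta+q/2)\pmod{2\pi},\qquad n=0,\dots,q-1,\quad g\in\mathbb Z .
\end{equation}
At a.e. $\beta$, the eigenvalues thus form exactly $q$ ladders, counted with multiplicity. Ref.~\cite{dana} obtained this for $q=1$.

To prove (ii), note that by (\ref{hf}) and (D) each piece splits, up to a null set, into countably many sets on which $|\lambda(\beta)-\lambda(\beta')|\ge c|\beta-\beta'|$. The preimage of a null set of QEs is therefore a null set of $\beta$. Hence every spectral measure of $\hat U$ is absolutely continuous.

For the multiplicity, (\ref{hf}) provides a set $\mathcal A\subset[0,2\pi)$ of positive measure on which $\omega(p)$ is Lipschitz, with some constant $C$. For large $j$, the difference quotients of $\omega(p+2\pi j)$ on $\mathcal A$ lie within $C$ of $j/\hs$. Take an interval of length $2\pi/(j/\hs+C)$ centered at a density point of $\mathcal A$. The part of $\mathcal A$ inside it is mapped injectively into the QE circle, onto a set whose measure tends to $2\pi$ as $j\to\infty$. So a.e. QE belongs to infinitely many of these images.

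The sets $\mathcal A+2\pi j$ are disjoint, and on each of them the spectral measure is equivalent to Lebesgue measure on its image. The multiplicity is therefore infinite a.e. The free propagator has the same spectral type and multiplicity, which proves (ii).

It remains to derive the motion in position. Let $\Psi$ be supported on one piece $\mathcal B$, with $\Psi(\beta)$ in the range of $\Pi(\beta)$; such states span a dense subspace. For real $a$ and $\delta=a/s$, the operator $e^{i\delta\hat x}$ shifts $\beta$ by $\delta$. For large $s$,
\[
\big(\hat U^{-s}e^{i\delta\hat x}\hat U^s\Psi\big)(\beta)=\lambda(\beta-\delta)^s\,U_\beta^{-s}\Psi(\beta-\delta).
\]
Translations are continuous in $L^2$. We may thus replace $\Psi(\beta-\delta)$ by $1_{\mathcal B}(\beta-\delta)\Psi(\beta)$, with an error that tends to zero. What remains is
\[
1_{\mathcal B}(\beta-\delta)\,[\lambda(\beta-\delta)/\lambda(\beta)]^s\,\Psi(\beta),
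\]
which tends to $e^{iav(\beta)}\Psi(\beta)$ in $L^2$ by (\ref{hf}). Hence $\hat U^{-s}e^{ia\hat x/s}\hat U^s\to e^{ia\hat v}$ strongly for every $a$. By (D), $\hat v$ has no eigenvalues. This proves (iii).

For every normalized initial state, the distribution of $x/s$ therefore converges to a law without atoms. No fraction of a wavepacket stays behind or travels at a single speed.

In conclusion, the regular subspectra of Ref.~\cite{dana} exhaust the quantum dynamics of the kicked particle. For any analytic potential and any chaos strength, the kicks amount to a symmetry-preserving change of basis and a periodic correction to the free dispersion law. The QE states are localized in momentum, while wavepackets spread ballistically in position and the spectrum on the line is that of a free particle. No arithmetic condition on $\hbar$ is needed.

Localization is asserted only for a.e. $\beta$. This loses nothing for normalizable states on the line, but it does not cover the rotor at the single value $\beta=0$, where localization can fail \cite{gu,cg}. We have not determined the regularity of $f$ or the localization length. Nor do we address the Poisson spacing law observed numerically in Ref.~\cite{dana}.

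\end{document}
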